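\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.08in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\1}{\mathbf 1}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\ptt}{p_{2\to2}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Aut}{\operatorname{Aut}}

\title{\bf Intersections of percolation clusters\\ and the uniqueness threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The recurrence threshold of branching random walk is the point at which its Green function ceases to be bounded on $L^2$. The corresponding point for Bernoulli percolation is denoted $\ptt$. We prove that, on every quasi-transitive graph, $\ptt$ is exactly the threshold for two independent clusters to have infinite intersection. We deduce that $\ptt$ equals the uniqueness threshold $p_u$ for every Cayley graph of every group with an infinite amenable normal subgroup, for the product of a regular tree with any infinite quasi-transitive graph, and for Bruhat--Tits buildings of split simple groups of higher rank. In particular, connection probabilities on these graphs decay exponentially for all $p<p_u$.

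On every nonamenable unimodular transitive graph, we show that at $\ptt$ itself the intersection is finite and clusters are tree-like. We also show that connection probabilities decay exponentially along random walks whenever there is not a unique infinite cluster.
\end{abstract}

\section{Introduction}

Let $G=(V,E)$ be an infinite, connected, locally finite graph with a root $o$. In \emph{Bernoulli bond percolation}, each edge is open with probability $p$, independently of the others. We write $K_x$ for the open cluster of $x$, put $\tau_p(x,y)=\P_p(x\lra y)$, and let $T_p$ be the matrix with entries $\tau_p(x,y)$. Infinite clusters appear at the critical probability $p_c$, and the \textbf{uniqueness threshold} $p_u$ is the infimum of those $p$ for which there is exactly one. A third parameter, introduced in \cite{Hyp}, is the \textbf{$L^2$ boundedness threshold}
\[
\ptt=\sup\{p:\|T_p\|<\infty\},
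\]
where $\|\cdot\|$ is the operator norm on $L^2(V)$. Quasi-transitive graphs satisfy $p_c\le\ptt\le p_u$. A recent preprint \cite{OpenAI} proves that the first inequality is strict when $G$ is nonamenable, settling the non-uniqueness conjecture of Benjamini and Schramm \cite{BS96}. Below $\ptt$ the model is well understood: the triangle diagram is finite, $\tau_p$ decays exponentially in the distance, and clusters are ballistic \cite{L2}. Much less is known about what happens at $\ptt$ and beyond.

The natural guide is branching random walk. Let $P$ be the transition operator of simple random walk on a nonamenable unimodular transitive graph. Three things change when the mean offspring passes the \emph{recurrence threshold} $\|P\|^{-1}$. The Green function stops being bounded on $L^2$, two independent copies start to intersect infinitely often, and the trace starts to fill the graph. Hutchcroft \cite{NonInt} proved that two copies still have finite intersection at the threshold, and deduced that the trace is then tree-like. He proposed finding conditions under which percolation at $p_u$ can be compared with this process. For percolation the three changes might occur at three different parameters. Our first theorem shows that the first two always occur together.

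Let $K'_y$ be the cluster of $y$ in a second, independent configuration, and write $I=K_o\cap K'_o$. We keep the notation $\P_p$ for the joint law. Note that
\begin{equation}\label{eq:bubble}
\E_p|I|=\sum_{u\in V}\tau_p(o,u)^2\le\|T_p\|^2 .
\end{equation}

\begin{theorem}\label{thm:main}
Let $G$ be quasi-transitive. If $p>\ptt$ then $I$ is infinite with positive probability. Consequently,
\[
\ptt=\sup\Bigl\{p:\sum_{u\in V}\tau_p(o,u)^2<\infty\Bigr\}=\sup\bigl\{p:\P_p(|I|<\infty)=1\bigr\}.
\]
\end{theorem}

This is an $L^2$ counterpart of the sharpness theorem of Menshikov \cite{Men} and Aizenman and Barsky \cite{AB}, which identifies $p_c$ with the threshold for $T_p$ to be bounded on $L^1$. On a nonamenable graph it concerns a transition inside the supercritical phase.

The third change can come strictly later: trees and tessellations of the hyperbolic plane have $\ptt<p_u$ \cite[Section 6.2]{Hyp}. To our knowledge, the only nonamenable graphs known to have $\ptt=p_u$ are those of Hutchcroft and Pan \cite{HP2}, namely products of a regular tree with an amenable Cayley graph, lamplighters over a regular tree, and close variants. Their argument uses the radial symmetry of the tree and, as they point out, does not cover arbitrary Cayley graphs of the same groups. Theorem~\ref{thm:main} lets us go much further.

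\begin{theorem}\label{thm:pu}
The equality $p_u=\ptt$ holds for each of the following graphs.
\begin{enumerate}
\item Any Cayley graph of a finitely generated group with an infinite amenable normal subgroup.
\item The Cartesian product $\T\times H$ of a regular tree of degree at least three with any infinite, connected, locally finite, quasi-transitive graph.
\item The $1$-skeleton of the Bruhat--Tits building of a split, simply connected, almost simple group of rank at least two over a non-archimedean local field, such as $\mathrm{SL}_3(\mathbb Q_2)$.
\end{enumerate}
\end{theorem}

On these graphs the conclusions of \cite{L2}, including exponential decay of $\tau_p$, therefore hold for every $p<p_u$. Those that are transitive and nonamenable have non-uniqueness at $p_u$, by \eqref{eq:schramm} below. For the first family this was proved in \cite{HP1} when the subgroup has exponential growth in the ambient group. No growth assumption is needed here.

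Next we describe the critical point. The first two parts of the following theorem are percolation analogues of the two main results of \cite{NonInt}. We write $\preccurlyeq$ for entrywise inequality of matrices.

\begin{theorem}\label{thm:critical}
Let $G$ be nonamenable, unimodular and transitive. There are constants $c,C>0$ such that the following hold.
\begin{enumerate}
\item $\P_{\ptt}(|I|\ge n)\le Cn^{-c}$ for every $n\ge1$. In particular, $I$ is almost surely finite if and only if $p\le\ptt$.
\item At $\ptt$, every $2$-edge-connected component of the open subgraph is almost surely finite. Thus each cluster consists of finite pieces joined in the pattern of a tree.
\item If $0<p<q\le\ptt$ then $T_p^2\preccurlyeq C(q-p)^{-C}T_q$ and $\|T_p\|\le C(\ptt-p)^{-C}$.
\end{enumerate}
\end{theorem}

When Theorem~\ref{thm:pu} also applies, this describes percolation at $p_u$. As an example, Corollary~\ref{cor:TT} determines $\tau_{p_u}$ on $\T\times\T$ up to polynomial factors.

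Exponential decay in the distance can fail below $p_u$, as it does on $\Z^2*\Z$. Our last theorem shows that an averaged form survives. Let $X$ be simple random walk started at $o$, and put $\sigma_p(n)=\E[\tau_p(X_0,X_n)]$.

\begin{theorem}\label{thm:walk}
Let $G$ be nonamenable, unimodular and transitive, and let $p\in(0,1)$. Either there is almost surely a unique infinite cluster, or there is $\lambda<1$ such that $\sigma_p(n)\le\lambda^n$ for all $n$.
\end{theorem}

Such decay was proved for $p\le p_c$ by Schramm (see \cite{Kozma}) and for $p\le\ptt$ in \cite{Hyp}. In the whole non-uniqueness phase it was known that $\inf\tau_p=0$ \cite{LS} and that the walk visits each cluster finitely often \cite{HP1}. In the language of \cite{AFH}, the theorem says that non-unique clusters have co-spectral radius less than one.

\medskip\noindent\textbf{About the proof.}
The main step is a convolution inequality. If $I$ is finite at some parameter above $q$, then $T_p^2$ is bounded entrywise by $T_q$ times a negative power of $q-p$. Squaring repeatedly, with summable increments of the parameter, controls all powers of $T_p$ and hence its norm. To obtain the inequality we compare the expected size of $K_x\cap K'_y$ with the probability that it is nonempty. We do this by applying the last-pivotal-edge decomposition of \cite{AB} to each configuration in turn, and running a bootstrap in the spirit of \cite{Men}.

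For Theorem~\ref{thm:pu}, we observe that an automorphism $\gamma$ which moves infinitely many points of $I$ a bounded distance produces a connection from $o$ to $\gamma o$. This develops ideas of Schonmann \cite{Sch} and Peres \cite{Peres}, and is related to the backscattering arguments of \cite{LalS,HP2}. Theorems~\ref{thm:critical} and~\ref{thm:walk} use the Magic Lemma of Benjamini and Schramm \cite{BS01}, much as in \cite{NonInt,HP1}. We do not use the results of \cite{OpenAI}.

\begin{remark}
We do not identify the optimal exponents in Theorem~\ref{thm:critical}, so that a full mean-field theory at $p_u$ remains to be developed. Nor do we characterize the graphs with $p_u=\ptt$. For example, our methods do not decide the question for arbitrary Cayley graphs of a product of two free groups.
\end{remark}

\section{Background on percolation}

We use the Harris--FKG inequality and Russo's formula freely; see \cite{Grimmett}. Reimer's inequality \cite{Reimer} states that $\P_p(\mathscr A\circ\mathscr B)\le\P_p(\mathscr A)\P_p(\mathscr B)$ for arbitrary events on a finite graph, where $\circ$ denotes disjoint occurrence. For increasing events depending on finitely many edges, the inequality of van den Berg and Kesten \cite{BK} holds in the stronger form
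\begin{equation}\label{eq:BK}
\P_p\Bigl(\bigcup_i\mathscr A_i\circ\mathscr B_i\Bigr)\le(\P_p\otimes\P_p)\Bigl(\bigcup_i\mathscr A_i\times\mathscr B_i\Bigr).
\end{equation}
By \cite[Theorem 2.38]{Grimmett},
\begin{equation}\label{eq:power}
\tau_{p^\theta}(x,y)\ge\tau_p(x,y)^\theta\qquad\text{for }0<\theta<1.
\end{equation}
Both $\tau_p(x,y)$ and $\P_p(|I|\ge n)$ are left-continuous in $p$, being suprema of increasing continuous functions. If $G$ is quasi-transitive then \cite{LS,Tang}
\begin{equation}\label{eq:LRO}
\inf_{x,y}\tau_p(x,y)>0\quad\Longrightarrow\quad p\ge p_u .
\end{equation}

A transitive graph is \textbf{unimodular} if it obeys the \textbf{mass-transport principle}: $\sum_xF(o,x)=\sum_xF(x,o)$ for every automorphism-invariant $F:V^2\to[0,\infty]$. Cayley graphs are unimodular; see \cite[Chapter 8]{LP}. On any transitive graph we have
\begin{equation}\label{eq:schramm}
\sigma_p(n)\le\|P\|^n\qquad\text{for all }p\le\ptt,
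\end{equation}
as shown in \cite[Section 6.2]{Hyp}. Indeed, $\sigma_p$ is supermultiplicative by Harris--FKG and $\sigma_p(n)\le\|T_p\|\|P\|^n$. This gives the bound for $p<\ptt$, and left-continuity does the rest.

We will need two standard exploration arguments.

\begin{lemma}\label{lem:glue}
If $p<q$ then $\tau_q(x,y)\ge(q-p)\P_p(K_x\cap K'_y\ne\emptyset)$ for all $x,y\in V$.
\end{lemma}

\begin{proof}
Call the two configurations $\omega$ and $\omega'$. The configuration that agrees with $\omega$ on edges touching $K_x$ and with $\omega'$ elsewhere is a Bernoulli-$p$ percolation. If $K'_y$ meets $K_x$, follow an $\omega'$-open path from $y$ until it first enters $K_x$. This shows that $x$ and $y$ can be connected in the combined configuration by opening at most one edge. Now open each closed edge independently with probability $(q-p)/(1-p)$.
\end{proof}

\begin{lemma}\label{lem:near}
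Let $p>0$ and let $S$ be a set of vertices in a locally finite graph. Almost surely, every cluster with infinitely many vertices within a bounded distance of $S$ has infinitely many vertices in $S$.
\end{lemma}

\begin{proof}
By induction it suffices to treat distance one. Explore a given cluster one edge at a time. If infinitely many edges touching $S$ are examined, then almost surely infinitely many of them are open.
\end{proof}

\section{Proof of the main theorems}

\subsection{Sharpness for intersections}

In this subsection we work in a more general setting, which will be needed for buildings. Let $G_1,G_2$ be subgraphs of $G$, not necessarily connected, and let $W\subseteq V$. Let $\omega$ and $\omega'$ be independent percolations on $G_1$ and $G_2$, with clusters $K_x,K'_y$ and two-point functions $\tau^1,\tau^2$. Define
\[
I_{x,y}=K_x\cap K'_y\cap W\qquad\text{and}\qquad M_q(t)=\sup_{x\in G_1,\,y\in G_2}\E_q\bigl[1-e^{-t|I_{x,y}|}\bigr]\quad(t>0).
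\]

We start with a single configuration on a finite graph. Fix vertices $x,u$ and $\ell\in\{1,2,\dots,\infty\}$. When $x\lra u$, let $e_1,\dots,e_m$ be the open edges whose removal separates $x$ from $u$, in the order in which they are crossed from $x$. Put $a_0=x$, and let $a_j$ be the endpoint of $e_j$ on the side of $u$. Define the set of \textbf{pivots} and the \textbf{truncated cluster} by
\[
\Pi=\{a_j:0\le j\le m,\ j<\ell\},\qquad \hat K=\text{the cluster of $x$ after $e_\ell$ is closed},
\]
where $\hat K=K_x$ if $\ell>m$. When $x$ is not connected to $u$, both sets are empty.

\begin{lemma}\label{lem:pivot}
For every set of vertices $S$ and every decreasing event $\mathscr D$,
\[
\P_p(\mathscr D,\ \hat K\cap S\ne\emptyset)\le\sum_a\P_p(\mathscr D,\ a\in\Pi)\,\P_p(a\lra S).
\]
\end{lemma}

\begin{proof}
Suppose that $\mathscr D$ holds and $v\in\hat K\cap S$. The edges $e_i$ that also separate $x$ from $v$ form an initial segment $e_1,\dots,e_j$, with $0\le j<\ell$. Put $a=a_j$. The only open edges separating $a$ from $u$ are $e_{j+1},\dots,e_m$, and none of these separates $a$ from $v$. Join an auxiliary vertex to both $u$ and $v$ and apply Menger's theorem. This gives edge-disjoint, simple, open paths from $a$ to $u$ and from $a$ to $v$. If $j\ge1$, both lie beyond $e_j$.

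Closing any edges of the second path preserves $\mathscr D$, the connection from $x$ to $u$, and the identity of the first $j$ separating edges. Hence the states of the edges off this path witness $\mathscr D\cap\{a\in\Pi\}$, while the path witnesses $\{a\lra S\}$. Apply Reimer's inequality and sum over $a$.
\end{proof}

Now suppose that $G_1,G_2$ are finite and fix $x,y$. Given $u\in W$, define $\Pi,\hat K$ from $(\omega,x,u)$ and $\Pi',\hat K'$ from $(\omega',y,u)$. Put $J_u=\hat K\cap\hat K'\cap W$.

\begin{lemma}\label{lem:two}
Let $\omega$ and $\omega'$ have possibly different parameters, both at most $q$. For $s\ge0$ and $t>0$,
\[
\E\bigl[e^{-s|I_{x,y}|}(1-e^{-t|J_u|})\bigr]\le M_q(t)\,\E\bigl[e^{-s|I_{x,y}|}|\Pi||\Pi'|\bigr].
\]
\end{lemma}

\begin{proof}
Let $\mathcal G$ and $\mathcal H$ be Bernoulli subsets of $W$ with densities $1-e^{-s}$ and $1-e^{-t}$. Let $\tilde K_a,\tilde K'_a$ be the clusters of copies $\tilde\omega,\tilde\omega'$ of $\omega,\omega'$. Take all six objects independent. The event $\mathscr D=\{I_{x,y}\cap\mathcal G=\emptyset\}$ is decreasing in each of $\omega$ and $\omega'$. We apply Lemma~\ref{lem:pivot} conditionally, first to $\omega$ with $S=\hat K'\cap\mathcal H$, and then to $\omega'$ with $S=\tilde K_a\cap\mathcal H$. This gives
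\begin{align*}
\P(\mathscr D,\ \hat K\cap\hat K'\cap\mathcal H\ne\emptyset)
&\le\E\Bigl[\1_{\mathscr D}\sum_{a\in\Pi}\1(\tilde K_a\cap\hat K'\cap\mathcal H\ne\emptyset)\Bigr]\\
&\le\E\Bigl[\1_{\mathscr D}\sum_{a\in\Pi,\,a'\in\Pi'}\1(\tilde K_a\cap\tilde K'_{a'}\cap\mathcal H\ne\emptyset)\Bigr].
\end{align*}
Given $(\omega,\omega',\mathcal G)$, each indicator in the last sum has expectation at most $M_q(t)$.
\end{proof}

We use this lemma twice. The first application turns qualitative decay of $M$ into a power law.

\begin{prop}\label{prop:boot}
Suppose that $M_q(t)\to0$ as $t\downarrow0$. Then for each $0<p<q$ there is $A<\infty$ such that $M_p(t)\le(At)^{1/3}$ for all $t>0$.
\end{prop}

\begin{proof}
Suppose first that $G_1,G_2$ are finite, give both configurations parameter $q$, and take $\ell<\infty$. Write $N=|I_{x,y}|$, and note that $|\Pi||\Pi'|\le\ell^2\1(u\in I_{x,y})$. Summing Lemma~\ref{lem:two} over $u$ and integrating over $s\in[0,t]$ yields
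\[
\E\Bigl[(1-e^{-tN})\frac1N\sum_{u\in I_{x,y}}(1-e^{-t|J_u|})\Bigr]\le\ell^2M_q(t)^2,
\]
where the integrand is zero if $N=0$.

Let $0<r<q$, and retain each open edge independently with probability $r/q$. Let $I^-\subseteq I_{x,y}$ be the resulting intersection. For each $u\in I_{x,y}$ we have $I^-\subseteq J_u$ unless, in one of the two configurations, the edges $e_1,\dots,e_\ell$ exist and are all retained. This has conditional probability at most $2(r/q)^\ell$, so that
\[
\E\bigl[(1-e^{-tN})(1-e^{-t|I^-|})\bigr]\le\ell^2M_q(t)^2+2(r/q)^\ell M_q(t).
\]
The left side is at least $\frac13\P(t|I^-|\ge1)$. Also, $1-e^{-\delta z}\le\1(z\ge1)+2\delta(1-e^{-z})$ for $\delta,z\ge0$. Thus $M_q(t)\le\delta$ implies
\[
M_r(\delta t)\le(3\ell^2+2)\delta^2+6(r/q)^\ell\delta .
\]
This implication extends to infinite graphs by exhaustion, since passing to subgraphs can only decrease $M_q$. Take $\ell=\lceil\delta^{-1/8}\rceil$ and $r=q-\delta^{1/16}$. For all $\delta$ below a universal constant and all $q>\delta^{1/16}$, we obtain
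\begin{equation}\label{eq:step}
M_q(t)\le\delta\quad\Longrightarrow\quad M_{q-\delta^{1/16}}(\delta t)\le\delta^{3/2}.
\end{equation}

Put $\delta_{j+1}=\delta_j^{3/2}$ and $t_{j+1}=\delta_jt_j$. Choose $\delta_0$ so small that \eqref{eq:step} applies and $\sum_j\delta_j^{1/16}<q-p$, and choose $t_0$ with $M_q(t_0)\le\delta_0$. Then $M_p(t_j)\le\delta_j$ for every $j$. The ratio $t_j/\delta_j^2$ is constant, so $\delta_j^3=\delta_{j+1}^2\le t_{j+1}/t_0$. By monotonicity in $t$, the claim holds with $A=1/t_0$.
\end{proof}

The second application turns any power law into a converse to Markov's inequality.

\begin{prop}\label{prop:moment}
Let $\alpha\ge1$, and suppose that $M_q(t)\le(At)^{1/\alpha}$ for all $t>0$. Then for $0<p<q$, $x\in G_1$ and $y\in G_2$,
\[
\sum_{u\in W}\tau^1_p(x,u)\tau^2_p(y,u)\le2^\alpha A\Bigl(1+\frac{\alpha}{q-p}\Bigr)^{2\alpha}\P_q(I_{x,y}\ne\emptyset).
\]
\end{prop}

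\begin{proof}
By exhaustion we may assume that $G_1,G_2$ are finite. Fix $u\in W$ contributing to the sum. Put $f_1(r)=\tau^1_r(x,u)$, $f_2(r)=\tau^2_r(y,u)$ and $\kappa_i=1+f_i'/f_i$. Give $\omega,\omega'$ parameters $r_1,r_2\in[p,q]$, and evaluate $f_i,\kappa_i$ at $r_i$. Take $\ell=\infty$ and $s=0$. By Russo's formula, $\E|\Pi|=f_1+r_1f_1'\le f_1\kappa_1$, and similarly for $\Pi'$. With $N=|I_{x,y}|$, Lemma~\ref{lem:two} gives
\[
\E\bigl[\1(u\in I_{x,y})(1-e^{-tN})\bigr]\le(At)^{1/\alpha}\kappa_1\kappa_2f_1f_2 .
\]
Choose $t=A^{-1}(2\kappa_1\kappa_2)^{-\alpha}$, so that the right side is half of $\P(u\in I_{x,y})=f_1f_2$. Since $1/N\ge2te^{-tN}$, it follows that
\begin{equation}\label{eq:inverse}
\E\Bigl[\frac{\1(u\in I_{x,y})}N\Bigr]\ge tf_1f_2=\frac1{2^\alpha A}\cdot\frac{f_1}{\kappa_1^\alpha}\cdot\frac{f_2}{\kappa_2^\alpha}.
\end{equation}

We now average over $r_1$ and $r_2$, chosen independently and uniformly in $[p,q]$. The function $g=f_i^{-1/\alpha}$ is positive and non-increasing, and $f_i\kappa_i^{-\alpha}=(g-\alpha g')^{-\alpha}$. The average of $g-\alpha g'$ is at most $g(p)(1+\alpha/(q-p))$. By Jensen's inequality, the average of $f_i\kappa_i^{-\alpha}$ is therefore at least $f_i(p)(1+\alpha/(q-p))^{-\alpha}$. To conclude, sum over $u$: for every $r_1,r_2$, the left sides of \eqref{eq:inverse} add up to at most $\P_q(I_{x,y}\ne\emptyset)$.
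\end{proof}

\subsection{$L^2$ boundedness via repeated squaring}

From now on $G_1=G_2=G$ and $W=V$ unless we say otherwise. We apply Proposition~\ref{prop:moment} between $p$ and $(p+q)/2$, and Lemma~\ref{lem:glue} between $(p+q)/2$ and $q$. This gives the \textbf{convolution inequality}: for $0<p<q$,
\begin{equation}\label{eq:conv}
M_{(p+q)/2}(t)\le(At)^{1/\alpha}\ \text{ for all }t\quad\Longrightarrow\quad T_p^2\preccurlyeq C_\alpha A(q-p)^{-2\alpha-1}T_q,
\end{equation}
where $C_\alpha$ depends only on $\alpha$.

The hypothesis can be checked on the diagonal. Indeed, $I_{x,x}=I_{x,y}$ when $x\lra y$ in $\omega'$. For $p<q$, Harris--FKG and Lemma~\ref{lem:glue} thus give
\[
\E_q\bigl[1-e^{-t|I_{x,x}|}\bigr]\ge\tau_q(x,y)\,\E_q\bigl[1-e^{-t|I_{x,y}|}\bigr]\ge(q-p)\,\E_p\bigl[1-e^{-t|I_{x,y}|}\bigr]^2,
\]
and hence
\begin{equation}\label{eq:diag}
M_p(t)^2\le\frac1{q-p}\sup_x\E_q\bigl[1-e^{-t|I_{x,x}|}\bigr].
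\end{equation}

\begin{lemma}\label{lem:square}
Let $p<q$ and $L,\beta\ge1$. If $T_r^2\preccurlyeq L(s-r)^{-\beta}T_s$ whenever $p\le r<s\le q$, then $\|T_p\|\le4^\beta L(q-p)^{-\beta}$.
\end{lemma}

\begin{proof}
Put $p_j=q-2^{-j}(q-p)$ and $L_j=2^{(j+1)\beta}L(q-p)^{-\beta}\ge1$, so that $T_{p_j}^2\preccurlyeq L_jT_{p_{j+1}}$. By induction,
\[
T_p^{2^n}\preccurlyeq\Bigl(\prod_{j<n}L_j^{2^{-j-1}}\Bigr)^{2^n}T_{p_n}\preccurlyeq D^{2^n}T_{p_n},\qquad\text{where }D=4^\beta L(q-p)^{-\beta}.
\]
Let $S$ be the restriction of $T_p$ to a finite set $F$ of vertices. It is symmetric with non-negative entries, and $T_{p_n}$ has diagonal entries $1$. Hence $\|S\|^{2^n}\le\operatorname{Tr}S^{2^n}\le|F|D^{2^n}$ for $n\geq1$. Take $2^n$-th roots, let $n\to\infty$, and then let $F\uparrow V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $I$ is almost surely finite at $p_0>0$. By Harris--FKG, so is each $I_{x,x}$. By quasi-transitivity and \eqref{eq:diag}, $M_q(t)\to0$ as $t\downarrow0$ for every $q<p_0$. Proposition~\ref{prop:boot} then gives, for each $0<q<p_0$, a constant $A$ such that $M_r(t)\le(At)^{1/3}$ for all $r\le q$ and $t>0$. By \eqref{eq:conv} and Lemma~\ref{lem:square} with $\beta=7$, we have $\|T_p\|<\infty$ for all $0<p<q$. Hence $p_0\le\ptt$. The equality of the three thresholds now follows from \eqref{eq:bubble}.
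\end{proof}

\subsection{The critical point via the Magic Lemma}

Let $G$ be unimodular and transitive, and write $B(v,r)$ for its balls. Let $A$ be a finite subset of a cluster $K$. We call $v\in K$ an \textbf{$(n,r)$-fork} for $A$ if there is a connected open subgraph $Q$ with $v\in Q\subseteq B(v,r)$ that has the following property. The open components left by deleting the vertices of $Q$ from $K$ can be divided into three groups, each containing at least $n$ points of $A$.

The next lemma is a variant of the Magic Lemma for trees \cite{BS01,NonInt}, and of the counting argument of Burton and Keane \cite{BuK}.

\begin{lemma}\label{lem:magic}
Consider a random partition of $V$ into finite sets, whose joint law with $\omega$ is automorphism-invariant. Suppose that the class $A_v$ of each vertex $v$ is contained in $K_v$. Then
\[
\P\bigl(o\text{ is an $(n,r)$-fork for }A_o\bigr)\le|B(o,2r)|/n .
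\]
\end{lemma}

\begin{proof}
By mass transport, this probability is the expected proportion of points of $A_o$ that are forks for $A_o$. It thus suffices to show that any $m\ge1$ forks for a finite set $A$, at pairwise distances greater than $2r$, satisfy $mn\le|A|$.

Their subgraphs $Q$ are disjoint. Contract each to a marked vertex, and take a rooted spanning tree of the contracted cluster. Weight each vertex by the number of points of $A$ it represents. The subtrees rooted at the children of a marked vertex can be divided into two groups, each of weight at least $n$.

We claim that a disjoint union of full descendant subtrees containing $j\ge1$ marks has weight at least $(j+1)n$. By summing over the topmost marks, it is enough to consider the subtree of a single marked vertex. Its two groups contain $j_1$ and $j_2$ marks, with $j_1+j_2=j-1$. They have weights at least $(j_i+1)n$, by induction if $j_i\ge1$ and by their choice if $j_i=0$. This proves the claim and the lemma.
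\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
\textbf{Item 1.} Let $\ptt/2\le p<\ptt$, so that the sets $I_{v,v}$ partition $V$ into finite classes. If $X,Y$ are independent random walks from $o$, then $\E[\tau_p(X_r,Y_r)]=\sigma_p(2r)$ by mass transport. By \eqref{eq:schramm} there are therefore $x_1,x_2,x_3\in B(o,r)$ with $\sum_{i<j}\tau_p(x_i,x_j)\le3\|P\|^{2r}$. By Harris--FKG, with probability at least
\[
\P_p(|I|\ge n+3r+1)^3-3\|P\|^{2r},
\]
the clusters $K_{x_i}$ are distinct and each $I_{x_i,x_i}$ has at least $n+3r+1$ points.

Let $Q$ be a union of three geodesics from $o$ to the $x_i$. On the event just described, opening the edges of $Q$ in both configurations makes $o$ an $(n,r)$-fork for $I$. This modification costs a factor of at most $p^{-6r}$, so Lemma~\ref{lem:magic} gives
\[
\P_p(|I|\ge n+3r+1)^3\le3\|P\|^{2r}+(2/\ptt)^{6r}|B(o,2r)|/n .
\]
Since $\|P\|<1$ and balls grow at most exponentially, taking $r$ to be a small multiple of $\log n$ gives a power law bound that is uniform in $p$. It extends to $\ptt$ by left-continuity.

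\textbf{Item 2.} By \eqref{eq:BK} and exhaustion, the probability that two edge-disjoint open paths join $o$ to a common vertex outside $B(o,R)$ is at most $\P_{\ptt}(I\not\subseteq B(o,R))$. This tends to zero as $R\to\infty$ by item 1.

\textbf{Item 3.} Taking $c<1$ in item 1, we have $\E_{\ptt}[1-e^{-t|I|}]\le C't^c$ for all $t>0$. By \eqref{eq:diag}, the hypothesis of \eqref{eq:conv} holds with $\alpha=2/c$ and $A=(2C'/(q-p))^{1/c}$. This proves the first inequality, and Lemma~\ref{lem:square} gives the second.
\end{proof}

\subsection{Completing the proof}

It remains to prove Theorem~\ref{thm:pu}. For $\gamma\in\Aut(G)$, let $\mathscr B_\gamma$ be the event that the displacement $d(u,\gamma u)$ is bounded on some infinite subset of $I$.

\begin{lemma}\label{lem:shift}
For $0<p<q$, $\gamma\in\Aut(G)$ and every integer $r\ge0$,
\begin{align}
\tau_q(o,\gamma o)&\ge(q-p)\,\P_p(\mathscr B_\gamma),\label{eq:shift1}\\
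\tau_q(o,\gamma o)&\ge\bigl(\tfrac{q-p}2\bigr)^{r+1}\,\P_p\bigl(d(u,\gamma u)\le r\text{ for some }u\in I\bigr).\label{eq:shift2}
\end{align}
\end{lemma}

\begin{proof}
The configuration $\gamma\omega'$ is a percolation independent of $\omega$, in which the cluster of $\gamma o$ is $\gamma K'_o\supseteq\gamma I$. On $\mathscr B_\gamma$, this cluster almost surely meets $K_o$, by Lemma~\ref{lem:near} applied conditionally on $\omega'$. On the event in \eqref{eq:shift2} the two clusters are within distance $r$. Raising the parameter to $(p+q)/2$ then makes them meet with conditional probability at least $((q-p)/2)^r$. In both cases we conclude by Lemma~\ref{lem:glue}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pu}, item 1]
Let $N$ be the normal subgroup, let $o$ be the identity, and let the group act on the left. We use three results from \cite[Section 1.1]{HP1} about clusters that have infinite intersection with $N$. Since $N$ is amenable, the thresholds for their existence and for their uniqueness agree. Since $N$ is infinite and normal, the second threshold is $p_u$. Below the first threshold, $|K_o\cap N|$ has an exponential tail. Thus, given $0<p<q<p_u$,
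\[
\chi:=\sum_{\gamma\in N}\tau_q(o,\gamma)<\infty .
\]

For $h\in N$ and any vertex $u$, the element $uhu^{-1}$ belongs to $N$ and moves $u$ by exactly $d(o,h)$. Summing \eqref{eq:shift2} over $\gamma\in N$ shows that $\{uhu^{-1}:u\in I\}$ is $\P_p$-almost surely finite.

Let $F\subseteq N$ be finite. If $I$ is infinite, then the tuple $(uhu^{-1})_{h\in F}$ is constant on an infinite subset of $I$. Its $|F|$ entries $\gamma$ are distinct, and $\mathscr B_\gamma$ holds for each of them. Summing \eqref{eq:shift1} over $N$ gives
\[
\chi\ge(q-p)\,|F|\,\P_p(|I|=\infty).
\]
Since $F$ may be arbitrarily large, $I$ is almost surely finite. Theorem~\ref{thm:main} gives $p\le\ptt$, and hence $p_u\le\ptt$.
\end{proof}

In the remaining two cases we show that $\inf_{x,y}\tau_p(x,y)>0$ for every $p\in(\ptt,1)$, which suffices by \eqref{eq:LRO}. Each step below establishes a statement for \emph{every} such $p$, using the earlier statements at smaller parameters in the same interval. Constants may depend on $p$.

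\begin{proof}[Proof of Theorem~\ref{thm:pu}, item 2]
Let $\T$ have degree $b+1$, write $o=(o_\T,o_H)$, and put $|v|=d(o_\T,v)$.

\emph{Step 1: $\tau_p(o,(v,o_H))\ge cb^{-|v|/2}$ whenever $|v|=2k\geq2$.} For each of the $(b+1)b^k$ vertices $w$ with $|w|=k+1$, choose $\gamma_w\in\Aut(\T)$ that fixes $w$ and all its descendants and has $|\gamma_wo_\T|=2k$. This can be done by exchanging two other branches at the parent of $w$. If $I$ is infinite, then it has infinitely many points either over the ball of radius $k$ in $\T$ or over the subtree of some $w$. In both cases some $\mathscr B_{\gamma_w}$ holds. The claim follows from Theorem~\ref{thm:main}, a union bound, \eqref{eq:shift1} and radial symmetry.

\emph{Step 2: for some $R$, the set $I$ has infinite intersection with $G_R=\T\times B_H(o_H,R)$ with positive probability.} By Step 1 and \eqref{eq:power}, there is $v\ne o_\T$ with $\tau_p(o,(v,o_H))>b^{-|v|/2}$. The same inequality holds for percolation on $G_R$ if $R$ is large. By Harris--FKG, the vertices $(w,o_H)$ with $|w|=j|v|$ then contribute at least $1$ to the sum \eqref{eq:bubble} for $G_R$, for every $j$. Thus $p\ge\ptt(G_R)$. Now apply Theorem~\ref{thm:main} to the quasi-transitive graph $G_R$.

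\emph{Step 3: $\inf_{h\in H}\tau_p(o,(o_\T,h))>0$.} Every $\gamma\in\Aut(H)$ has bounded displacement on $G_R$. Step 2 and \eqref{eq:shift1} give a uniform bound on the orbit of $o_H$. This extends to $H$ by quasi-transitivity and Harris--FKG.

\emph{Step 4: $\inf_{v\in\T}\tau_p(o,(v,o_H))>0$.} By Step 3, the points of $\{o_\T\}\times H$ belong to $I$ with probability bounded below. With positive probability, infinitely many of them do. Every $\gamma\in\Aut(\T)$ has bounded displacement on this set, so \eqref{eq:shift1} applies again.

Steps 3 and 4 and Harris--FKG complete the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pu}, item 3]
Let $\Gamma$ be the group of rational points, which acts properly and quasi-transitively on $G$. Let $o$ be the vertex whose stabilizer $\Gamma_o$ is the group of integral points. Let $U$ be the unipotent radical of the standard Borel subgroup, and put $U_0=U\cap\Gamma_o$. Let $\Lambda$ be obtained by evaluating the cocharacters of the standard torus at a uniformizer. This is a free abelian group of rank at least two that normalizes $U$. Define
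\[
\Lambda^+=\{a\in\Lambda:aU_0a^{-1}\supseteq U_0\},\qquad\delta(a)=[aU_0a^{-1}:U_0]\quad(a\in\Lambda^+).
\]
We use the following standard facts; see \cite{Mac} for the first three.
\begin{enumerate}
\item[(i)] $\Lambda^+$ is a monoid generating $\Lambda$, the function $\delta$ is multiplicative, and $\sum_{a\in\Lambda^+}\delta(a)^{-s}<\infty$ for every $s>0$. The centre of $U$ is not compact.
\item[(ii)] (Cartan decomposition.) The sets $\Gamma_oao$ with $a\in\Lambda^+$ cover $\Gamma o$, and $|\Gamma_oao|\le C\delta(a)$.
\item[(iii)] (Iwasawa decomposition.) The sets $Uao$ with $a\in\Lambda$ are pairwise disjoint.
\item[(iv)] (Howe--Moore \cite{HM}.) Every continuous positive definite function on $\Gamma$ converges to a constant at infinity.
\end{enumerate}
The function $g\mapsto\tau_p(o,go)$ is continuous, strictly positive and positive definite. By (iv) and Harris--FKG, it suffices to show that it does not tend to zero.

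\emph{Step 1: there are linearly independent $a,b\in\Lambda^+$ with $a^{-1}b\in\Lambda^+$ and}
\begin{equation}\label{eq:ab}
\delta(a)\,\tau_p(o,ao)\,\tau_p(o,bo)>1.
\end{equation}
Theorem~\ref{thm:main}, Harris--FKG and (ii) give $\sum_{a\in\Lambda^+}\delta(a)\tau_p(o,ao)^2=\infty$. By (i), for every $s>0$ there are infinitely many $a$ with $\tau_p(o,ao)^2\ge\delta(a)^{-1-s}$. Using \eqref{eq:power} with $\theta(1+s)<1$, we see that $\delta(a)\tau_p(o,ao)^2$ is unbounded for every $p>\ptt$. Fix linearly independent $c_1,c_2\in\Lambda^+$. Given a nontrivial $a$, one of the choices $b=ac_i$ is independent of $a$, and $\tau_p(o,bo)\ge\tau_p(o,ao)\tau_p(o,c_io)$. This proves \eqref{eq:ab}.

\emph{Step 2: two clusters restricted to different directions have large intersections.} Choose $R$ so that \eqref{eq:ab} still holds when connections are restricted to $B(o,R)$. Let $W=Uo$, and let $G_1,G_2$ be the subgraphs induced by
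\[
\bigcup_{j\ge0}Ua^jB(o,R)\qquad\text{and}\qquad\bigcup_{j\ge0}Ub^jB(o,R).
\]
The group $a^nU_0a^{-n}\subseteq b^nU_0b^{-n}$ preserves both subgraphs and fixes both $a^no$ and $b^no$. The orbit of $o$ under this group has $\delta(a)^n$ points. By Harris--FKG and \eqref{eq:ab},
\[
\sum_{u\in W}\tau^1_p(a^no,u)\tau^2_p(b^no,u)\ge\delta(a)^n\,\tau^1_p(a^no,o)\,\tau^2_p(b^no,o)\longrightarrow\infty .
\]
By Propositions~\ref{prop:boot} and~\ref{prop:moment}, the corresponding $M_q(t)$ cannot tend to zero as $t\downarrow0$ for any $q>p$. Clusters in $G$ contain those in $G_1$ and $G_2$. So for every $p>\ptt$ there are $a,b,R$ as above, a constant $c>0$, and vertices $x_n\in G_1$, $y_n\in G_2$ whose clusters in $G$ satisfy
\begin{equation}\label{eq:large}
\P_p\bigl(|K_{x_n}\cap K'_{y_n}\cap W|\ge n\bigr)\ge c\qquad\text{for all }n.
\end{equation}
After decreasing $c$ we may assume, by Harris--FKG, that $x_n=u_na^{i_n}o$ and $y_n=u'_nb^{j_n}o$ with $u_n,u'_n\in U$.

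\emph{Step 3: $\tau_p(o,go)$ does not tend to zero.} If $d(x_n,y_n)$ is unbounded, this follows from \eqref{eq:large} and Lemma~\ref{lem:glue}. Otherwise, the vertices $(u_na^{i_n})^{-1}y_n\in Ua^{-i_n}b^{j_n}o$ range over a finite set. By (iii) and linear independence, $i_n$ and $j_n$ are bounded. Translating by $u_n^{-1}$, which preserves $W$, and passing to a subsequence, we may take $x_n$ and $y_n$ to be constant. Then \eqref{eq:large} and Harris--FKG show that $I\cap W$ is infinite with positive probability. Each $z$ in the centre of $U$ has constant displacement on $W$. By \eqref{eq:shift1}, $\tau_p(o,zo)$ is bounded below on this non-compact group.
\end{proof}

\section{Further results}

\noindent\textbf{The two-point function at $p_u$.}
The convolution inequality also gives lower bounds at the critical point. We illustrate this on a product of two trees.

\begin{corollary}\label{cor:TT}
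Let $G=\T\times\T$, where $\T$ is regular of degree $b+1\ge3$. There are $c,C>0$ such that
\[
c\,(1+d(x,y))^{-C}\,b^{-d(x,y)/2}\le\tau_{p_u}(x,y)\le b^{-d(x,y)/2}\qquad\text{for all }x,y\in V.
\]
\end{corollary}

\begin{proof}
We have $p_u=\ptt<1$ by Theorem~\ref{thm:pu} and \eqref{eq:schramm}. Write $\tau_p(i,j)$ for the connection probability of two vertices whose coordinates are at distances $i$ and $j$, and put $s_p(i,j)=b^{(i+j)/2}\tau_p(i,j)$. Harris--FKG gives $s_p(i,j)^{2m}\le\E_p|I|$ for every $m$. Hence $s_p\le1$ for $p<p_u$, and also for $p=p_u$ by left-continuity.

For the lower bound let $p=p_u^{1+\eps}$ with $\eps$ small. Then $p_u-p$ is of order $\eps$, and $s_p(i,j)\le b^{-\eps(i+j)/2}$ by \eqref{eq:power}. We use the bound $\|T_p\|\ge(1-p)/(\deg(o)(\ptt-p))$ of \cite{Hyp}; see also \cite[Section 3.1]{L2}. By Schur's test, the matrix $\1(d(v,w)=i)$ on $\T$ has norm at most $(i+1)b^{i/2}$. It follows that
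\[
\sum_{i,j\ge0}(i+1)(j+1)s_p(i,j)\ge c_0/\eps
\]
for some $c_0>0$. Given a large integer $k$, take $\eps=\frac12c_0(k+1)^{-4}$. The terms with $i,j\le k$ contribute at most $c_0/(2\eps)$, and those with $\max(i,j)>\eps^{-2}$ contribute $O(1)$. By symmetry there is therefore a pair $(i,j)$ with $i>k$ and $s_p(i,j)\ge\eps^8$.

Let $z$ be at coordinate distances $(2k,0)$ from $o$. At least $b^{i+j-k-1}$ vertices are at coordinate distances $(i,j)$ from both $o$ and $z$, so $T_p^2(o,z)\ge\eps^{16}b^{-k-1}$. Item 3 of Theorem~\ref{thm:critical} gives $\tau_{p_u}(2k,0)\ge ck^{-C}b^{-k}$. The general case follows by symmetry and Harris--FKG.
\end{proof}

\medskip\noindent\textbf{Decay along random walks.}
We finish by proving Theorem~\ref{thm:walk}. The argument is modelled on the fact that a proper, nonamenable, almost malnormal subgroup cannot be co-amenable. The use of spectral gap for Bernoulli shifts is in the spirit of \cite{CI}. The role of malnormality is played by a theorem of Tim\'ar \cite{Timar}: in Bernoulli percolation on a unimodular transitive graph, any two distinct infinite clusters are almost surely adjacent in only finitely many places.

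It follows that for every $n$, each cluster has only finitely many vertices within distance $n$ of any other given cluster. To see this, condition on $K_x$ and apply Lemma~\ref{lem:near} in $G\setminus K_x$, with $S$ the outer boundary of $K_x$.

\begin{proof}[Proof of Theorem~\ref{thm:walk}]
If there is no infinite cluster then $p\le p_c\le\ptt$, and \eqref{eq:schramm} applies. Suppose then that there are infinitely many. By supermultiplicativity, $\sigma_p(n)\le\lambda^n$ with $\lambda=\lim_n\sigma_p(n)^{1/n}$. Assume for contradiction that $\lambda=1$.

\emph{Almost invariant vectors.} Consider the equivariant measurable rules that assign to $(\omega,x)$ a vector $\xi_x\in\ell^2(\text{clusters of }\omega)$. Those with $\E\|\xi_o\|_2^2<\infty$ form a Hilbert space. By mass transport, $(P\xi)_x=\sum_yP(x,y)\xi_y$ defines a self-adjoint contraction of this space. Let $\zeta_x$ be the unit mass at $K_x$, so that $\langle\zeta,P^n\zeta\rangle=\sigma_p(n)$.

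Since $\lambda=1$, the norm of $(\frac{1+P}2)^n\zeta$ decays subexponentially. Hence $1$ is in the support of the spectral measure of $\zeta$, and the normalizations $\xi^n$ of these vectors satisfy $\langle\xi^n,P\xi^n\rangle\to1$. Thus
\[
\E\|\xi^n_x-\xi^n_y\|_2^2\longrightarrow0\qquad\text{for all }x,y\in V.
\]
Each $\xi^n_x$ is nonzero and is supported on the clusters within distance $n$ of $x$.

Put $F_x=\|\xi^n_x\|_2$. We claim that $F_o\to1$ in $L^2$. This follows from the spectral gap for factors of i.i.d.\ \cite{LN}, whose proof we recall. For each finite nonempty set $S$ of edges, let $V(S)$ be its set of endpoints and let $f_S(x)$ be the corresponding Fourier--Walsh coefficient of $F_x$. Mass transport gives
\[
\sum_yP(o,y)\operatorname{Cov}(F_o,F_y)=\sum_{S:\,o\in V(S)}\frac{\langle f_S,Pf_S\rangle}{|V(S)|}\le\|P\|\sum_{S:\,o\in V(S)}\frac{\|f_S\|_2^2}{|V(S)|}=\|P\|\operatorname{Var}F_o,
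\]
where $P$ now acts on $L^2(V)$ and has norm less than one. Since $\E F_o^2=1$ and $\E(F_o-F_y)^2\to0$, the claim follows.

\emph{Labels.} Give the clusters $C$ independent exponential variables $e_C$ of mean one. Let $L_n(x)$ be the cluster minimizing $e_C/w_x(C)$, where $w_x=(\xi^n_x)^2$. Given $\omega$, the probability that $L_n(x)=L_n(y)=C$ is at least $(w_x\wedge w_y)(C)/\|w_x\vee w_y\|_1$. The two labels therefore differ with conditional probability at most $\|w_x-w_y\|_1/F_x^2$, and so
\begin{equation}\label{eq:labels}
\P\bigl(L_n(x)\ne L_n(y)\bigr)\longrightarrow0\qquad\text{for all }x,y\in V.
\end{equation}

Next we show that $\P(L_n(o)=K_o)\to0$. Non-uniqueness implies $\inf_x\tau_p(o,x)=0$ \cite{LS}. Since $\tau_p(x,y)\le\tau_p(o,y)/\tau_p(o,x)$, for each $m$ we can successively choose $x_1,\dots,x_m$ that lie in distinct clusters with probability at least $1-1/m$. When they do and their labels agree, at most one of them is labelled by its own cluster. By transitivity and \eqref{eq:labels}, $\limsup_n\P(L_n(o)=K_o)\le2/m$.

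\emph{Conclusion.} Define an invariant partition of $V$ by
\[
A^n_x=\begin{cases}\{y\in K_x:L_n(y)=L_n(x)\}&\text{if }L_n(x)\ne K_x,\\ \{x\}&\text{otherwise.}\end{cases}
\]
In the first case, every point of $A^n_x$ is within distance $n$ of the cluster $L_n(x)$. All classes are therefore finite by Tim\'ar's theorem.

Since there are infinitely many infinite clusters, there is $r$ for which the following event has probability $\eta>0$: all edges of $B(o,r)$ are open, and $K_o\setminus B(o,r)$ has at least three infinite open components. For each fixed $R$, we have shown that $A^n_o\supseteq K_o\cap B(o,R)$ with probability tending to one. Hence, for every $m$,
\[
\liminf_{n\to\infty}\P\bigl(o\text{ is an $(m,r)$-fork for }A^n_o\bigr)\ge\eta .
\]
This contradicts Lemma~\ref{lem:magic} when $m>|B(o,2r)|/\eta$.
\end{proof}

\end{document}
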